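\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\D}{\mathcal{D}}
\newcommand{\cnt}{\mathrm{count}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\score}{\mathrm{score}}
\newcommand{\doc}{\textsc{Document Count}}
\newcommand{\sub}{\textsc{Substring Count}}

\title{Differentially Private Counting of Marginals and Non-Contiguous Patterns Beyond the Square-Root Barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Counts of contiguous patterns in a collection of documents can be published privately, accurately and in polynomial time. Much less is known when a pattern may skip positions. The basic case is the release of all marginals of a database with $d$ binary attributes. Since 2012, the fastest differentially private data structure with small error on every marginal has needed time $2^{\tilde O(\sqrt d)}$, and its underlying linear representation cannot be made smaller than $2^{\Omega(\sqrt d)}$.

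We give an $\epsilon$-differentially private data structure that answers every marginal with additive error $\alpha n+2^{\tilde O(d^{1/3})}/\epsilon$ and is constructed in time $n\cdot 2^{\tilde O(d^{1/3})}$, where $n$ is the number of records. The exponent $1/3$ was previously known only for average error under a given distribution of queries, or with construction time exponential in $d$. We show that it is optimal among data structures whose comparisons with a threshold are linear threshold functions of fixed features of the query.

The result follows from a general data structure for colored dominance counting in high dimension. For documents of length $\ell$ and patterns with any number of wildcards, it gives exponent $\tilde O(\ell^{1/3})$ for substring counting and $\tilde O(\ell^{2/3})$ for document counting, and it also supports mismatches. It further counts the documents that contain all patterns from an arbitrary set.
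\end{abstract}

\section{Introduction}

Differential privacy~\cite{DMNS06} asks that the output of an algorithm have nearly the same distribution when one person's record is replaced by another. A private \emph{data structure} is an especially useful kind of output. It is built once, and it can then be queried without limit and without further access to the data.

The usual benchmark for such data structures is the family of \emph{marginals}. Each record has $d$ binary attributes. A query fixes the values of some attributes and asks how many records agree with them. Itemset supports and contingency tables are of this form. If running time is ignored, all $3^d$ marginals can be released with error $0.01n$ from $n=\mathrm{poly}(d)$ records~\cite{BLR08,HR10}, but the known algorithms take time at least $2^d$. Releasing marginals efficiently is a long-standing open problem~\cite{BCD07,GHRU11,TUV12}. To the best of our knowledge, the fastest algorithm that is accurate on every marginal is still that of Thaler, Ullman and Vadhan~\cite{TUV12}. Its running time and the number of records it needs are both $2^{\tilde O(\sqrt d)}$.

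The same problem arises for text. Bernardini, Bille, G{\o}rtz and Steiner~\cite{BBGS24} showed how to count all \emph{contiguous} patterns in documents of length $\ell$, in polynomial time and with near-optimal error. Their method depends on contiguity: the patterns found in one document lie on $\ell$ paths of a trie. They list itemset mining as a related but different problem. Indeed, once patterns may contain wildcards, or a query may ask for several patterns together, one document satisfies exponentially many queries, and the problem contains the release of marginals.

In this paper, we reduce the exponent for marginals from $1/2$ to $1/3$, and we obtain corresponding data structures for non-contiguous patterns.

There are two obstacles. First, the algorithm of~\cite{TUV12} approximates every record by a low-degree polynomial in the query and adds up these polynomials. No linear representation of this kind can have dimension below $2^{\Omega(\sqrt d)}$. Second, the known way around this bound is to \emph{learn} the answers from sample queries~\cite{HRS12}. That gives accuracy only on most queries from a given distribution, and repairing the remaining ones requires a search through all queries.

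We avoid both obstacles by privately building a decision tree on the query. The tree depends on the data, but it is valid for all queries at once. At each leaf, almost every record is either known not to match or can fail in only a few places. For the records of the second kind, a polynomial of much lower degree is enough. This way of splitting the data has a history in combinatorics, communication complexity and learning, most recently in the agnostic learner of Diakonikolas, Kane and Ren~\cite{DKR25}. Section~\ref{sec:related} says what we take from that work.

We do not reach polynomial time. As in~\cite{TUV12}, the guarantees are useful only for databases of superpolynomial size. Our results also do not cover general subsequence patterns.

\subsection{Setup and Results}

A database $\D$ is a sequence of $n$ records. Two databases are \emph{neighboring} if they differ in one record.

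\begin{definition}[Differential Privacy]
An algorithm $A$ is $\epsilon$-differentially private if $\Pr[A(\D)\in U]\le e^{\epsilon}\Pr[A(\D')\in U]$ for all neighboring $\D,\D'$ and all sets $U$ of outputs.
\end{definition}

A data structure has \emph{additive error} $E$ if its answer to every query is within $E$ of the true count. Throughout, $\epsilon>0$ and $\alpha,\beta\in(0,1/2]$. We write $[a,b]$ for an interval of integers unless we say that it is real, and $\log$ for the binary logarithm. The notation $\tilde O$ hides polylogarithmic factors, including those in $1/\alpha$. Arithmetic operations and samples from the Laplace distribution have unit cost.

\paragraph{Patterns with wildcards and mismatches.}
A document is a string of length at most $\ell$ over an alphabet $\Sigma$. A pattern is a nonempty string $P$ of length at most $\ell$ over $\Sigma\cup\{\texttt{?}\}$. A \emph{$\kappa$-occurrence} of $P$ in a document $S$ is a position at which $P$ fits inside $S$ and at most $\kappa$ letters of $P$ other than \texttt{?} differ from the aligned letters of $S$. We extend the two problems of~\cite{BBGS24} as follows.
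\begin{itemize}
\item \sub: the total number of $\kappa$-occurrences of $P$ in the database.
\item \doc: the number of documents with a $\kappa$-occurrence of $P$.
\end{itemize}

\subsubsection{Main results}

\begin{theorem}\label{thm:marg}
Let $d\ge2$. There are $N=2^{O(d^{1/3}\log^4(d/\alpha))}$ and an $\epsilon$-differentially private algorithm with the following guarantee. Given $n$ records from $\{0,1\}^d$, with probability at least $1-\beta$ it outputs a data structure for all $3^d$ marginals with additive error
\[
\alpha n+\epsilon^{-1}N\log(1/\beta).
\]
The construction takes $O(nN)$ time. The space and the query time are $O(N)$.
\end{theorem}In particular, error $0.01n$ is possible with $2^{\tilde O(d^{1/3})}/\epsilon$ records. We get similar improvements for strings.

\begin{theorem}\label{thm:wild}
Let $\kappa\in[0,\ell]$ and $\lambda=\log(2\ell|\Sigma|/\alpha)$. The guarantees of Theorem~\ref{thm:marg} hold for databases of $n$ documents and all patterns with wildcards, with
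\begin{enumerate}
\item $N=2^{O(\ell^{1/3}(\kappa+1)^{2/3}\lambda^4)}$ for \sub, and
\item $N=2^{O(\ell^{2/3}(\kappa+1)^{2/3}\lambda^4)}$ for \doc.
\end{enumerate}
\end{theorem}

For a constant alphabet and $\kappa=0$, the approach of~\cite{TUV12} gives exponent $\tilde O(\ell^{1/2})$ for the first problem. Combined with the polynomials of Bun, Kothari and Thaler~\cite{BKT19}, it gives $\tilde O(\ell^{3/4})$ for the second.

The next theorem concerns queries that are \emph{sets} of ordinary patterns. When all the patterns are single letters, it gives itemset supports for transactions of at most $\ell$ items.

\begin{theorem}\label{thm:multi}
Let $\ell\ge2$. There are $N=2^{O((\ell/\alpha)^{1/3}\log^4(\ell/\alpha))}$ and an $\epsilon$-differentially private algorithm with the following guarantee. Given $n$ documents, with probability at least $1-\beta$ it outputs a data structure that estimates, for every set $\mathcal Q\subseteq\Sigma^{[1,\ell]}$, the number of documents containing all strings of $\mathcal Q$, with additive error
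\[
\alpha n+\epsilon^{-1}N\left(\log^2(n/\beta)+\log|\Sigma|\right).
\]
The construction takes $O(nN)+\mathrm{poly}(n,\ell,|\Sigma|)$ time, the space is $O(N)$, and a query takes $O(N)$ time plus the time to read it.
\end{theorem}

\subsubsection{Lower Bounds}

Let the queries be marginals. A family of data structures has a \emph{linear decoder of dimension $N$} if there is a fixed map $\varphi$ from queries to $\mathbb R^N$ such that each structure in the family answers every query $T$ with $\langle w,\varphi(T)\rangle$, for some vector $w$ depending on the structure. It has a \emph{threshold decoder of dimension $N$} if there is a fixed $\varphi$ such that, for each structure and each $\theta\in\mathbb R$, some $w$ satisfies, for all $T$,
\[
\text{the answer to $T$ exceeds $\theta$}\iff\langle w,\varphi(T)\rangle>0 .
\]
The data structure of~\cite{TUV12} has a linear decoder.

\begin{theorem}\label{thm:lower}
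Let $n\ge d$. Consider a family that contains, for each database of $n$ records from $\{0,1\}^d$, a data structure for all marginals with additive error $E$.
\begin{enumerate}
\item If $E\le n/3$, every linear decoder for the family has dimension $2^{\Omega(\sqrt d)}$.
\item If $E<n/(4d^{1/3})$, every threshold decoder for the family has dimension $2^{\Omega(d^{1/3})}$.
\end{enumerate}
The data structures of Theorem~\ref{thm:marg} have a threshold decoder of dimension $2^{O(d^{1/3}\log^4(d/\alpha))}$.
\end{theorem}

The two lower bounds follow quickly from known rank bounds and do not use privacy. They show that our exponent is optimal for its type of decoder. They do not exclude faster algorithms of other types.

\subsubsection{Colored Dominance Counting}

Theorems~\ref{thm:marg}--\ref{thm:multi} follow from one general result. Here a record is a collection of at most $s$ points from $[0,m]^d$, which we think of as having the same color. A query is a vector $\tau\in[0,m]^d$. A point $x$ \emph{violates} coordinate $i$ if $x_i<\tau_i$, and it \emph{matches} $\tau$ if it violates at most $\kappa$ coordinates. Let $\cnt_\kappa(\tau,\D)$ be the number of records that contain a matching point.

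\begin{theorem}\label{thm:general}
Let $d,m,s\ge1$ and $\kappa\in[0,d-1]$, and put
\[
K=(ds)^{1/3}(\kappa+1)^{2/3},\qquad \lambda=\log(2dms/\alpha).
\]
There are $N=2^{O(K\lambda^4)}$ and an $\epsilon$-differentially private algorithm that, with probability at least $1-\beta$, outputs a data structure for $\cnt_\kappa$ with additive error $\alpha n+\epsilon^{-1}N\log(1/\beta)$. The construction takes $O(nN)$ time. The space and the query time are $O(N)$.
\end{theorem}

\subsection{Technical Overview}

We describe the ideas for a query $T\subseteq[1,d]$ that asks how many records have all attributes in $T$. We say that a record \emph{misses} the attributes it does not have.

{\bf Simple approach.}
A record satisfies $T$ exactly when the number $z$ of its misses in $T$ is zero. A polynomial of degree $\tilde O(\sqrt d)$ approximates this condition for $z\in[0,d]$. Since $z$ is linear in the indicator vector of $T$, each record yields a polynomial in the query with $2^{\tilde O(\sqrt d)}$ coefficients. The sum of these polynomials can be released with Laplace noise.

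{\bf Idea for improvement.}
Suppose we know a set $U\supseteq T$. If a record misses at most $r$ attributes of $U$, then $z\le r$, and degree $\tilde O(\sqrt r)$ suffices. Call the other records heavy. Some attribute $i\in U$ is missed by at least an $r/d$ fraction of the heavy records. If $i\in T$, all of those records fail the query and can be set aside. If $i\notin T$, we can remove $i$ from $U$. The first case occurs only $\tilde O(d/r)$ times before almost no heavy record is left.

{\bf Our algorithm.}
We do not know $T$ at construction time, so we follow both cases. The resulting tree has depth up to $d$, but only $\tilde O(d/r)$ steps on a path are of the first kind. Hence it has $2^{\tilde O(d/r)}$ nodes. We choose each branching attribute from noisy counts, and at each leaf we release one noisy polynomial. Taking $r=d^{2/3}$ balances the size of the tree against the size of the polynomials.

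When a record consists of $s$ points, we build a single tree for the points of all records together. This costs only a factor $\log s$ in the exponent of the tree size. The leaf polynomials must now also compute an OR of $s$ conditions, so they have degree $\tilde O(\sqrt{sr})$. The balance is then at exponent $(ds)^{1/3}$. For \doc, the points of a document are its suffixes.

\subsection{Related Work}\label{sec:related}

{\bf Private marginals.}
For small average error over product distributions of queries, polynomial time suffices when $\alpha$ is constant~\cite{GHRU11,CKKL12}. Hardt, Rothblum and Servedio~\cite{HRS12} obtain time $2^{\tilde O(d^{1/3})}$ for average error over a distribution of queries that the algorithm can sample. Their worst-case version uses equally few records, but it goes through all queries. Chandrasekaran, Thaler, Ullman and Wan~\cite{CTUW14} answer online queries from polynomially many records, in time slightly below $2^{\Theta(d)}$ per query. Producing private \emph{synthetic} records is hard under cryptographic assumptions, already for two-way marginals~\cite{UV11}.

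{\bf Private pattern counting.}
Guo, Holland and Wu~\cite{GHW26} mine frequent contiguous substrings in near-linear time, with an error comparable to that of~\cite{BBGS24}. Steiner~\cite{Ste24} studies matching with mismatches in a single string, where neighboring inputs differ in one letter.

{\bf Origins of the technique.}
Branching on the most frequent element is the method of Kleitman and Winston~\cite{KW82}. Shrinking the universe until the sets are small is the idea of the disjointness protocol of Babai, Frankl and Simon~\cite{BFS86}. Klivans and Servedio~\cite{KS04} obtained exponent $1/3$ for learning DNF formulas by placing Chebyshev polynomials at the leaves of a decision tree. The same balance appears in quantum communication~\cite{BGK15}.

The closest work is that of Diakonikolas, Kane and Ren~\cite{DKR25}. They learn disjunctions agnostically in time $2^{\tilde O(d^{1/3})}$ by separating heavy from light examples, and we take this separation from them. Their algorithm outputs one hypothesis for one labeled distribution. The known reduction from data release to agnostic learning~\cite{GHRU11} controls the number of statistical queries but not the running time, so it does not give Theorem~\ref{thm:marg}. What we add is a single private structure that is accurate on all queries, together with its extension to ordered coordinates, mismatches and records with many points.

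\subsection{Outline}
Section~\ref{sec:prelim} collects tools on polynomials and privacy. Section~\ref{sec:main} proves Theorem~\ref{thm:general}. Section~\ref{sec:apps} derives Theorems~\ref{thm:marg}--\ref{thm:multi}, and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Polynomial Preliminaries}

The \emph{weight} $\wt(f)$ of a real polynomial is the sum of the absolute values of its coefficients. Weight is subadditive and submultiplicative. Hence, for univariate $p$,
\begin{equation}\label{eq:comp}
\wt(p\circ f)\le \wt(p)\cdot\max\{1,\wt(f)\}^{\deg p}.
\end{equation}
We use the following classical facts.

\begin{fact}\label{fact:cheb}
The Chebyshev polynomial $C_k$ of degree $k\ge1$ has weight at most $3^k$. It satisfies $|C_k(y)|\le1$ for $|y|\le1$, it is increasing for $y\ge1$, and $C_k(1+y)\ge 2^{k\sqrt y-1}$ for $0\le y\le1$.
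\end{fact}

\begin{fact}[Markov's inequality]\label{fact:markov}
If $p$ has degree at most $k$ and $|p|\le1$ on the real interval $[0,s]$, then $|p'|\le 2k^2/s$ on that interval.
\end{fact}

The next lemma uses the standard device of multiplying an interpolating polynomial by a Chebyshev polynomial~\cite{KLS96}.

\begin{lemma}\label{lem:inner}
For integers $r,t\ge1$ there is an integer $g=O(\sqrt{rt}\log(2r))$, $g\ge1$, with the following property. For every $j\in[0,t]$ there is a polynomial $p_j$ of degree at most $g$ and weight at most $2^{g+1}$ such that, for all integers $z\in[0,r]$,
\[
p_j(z)=1\ \text{ if } z\le j,\qquad |p_j(z)|\le 2^{-t}\ \text{ if } z>j.
\]
It can be computed in $\mathrm{poly}(r,t)$ time.
\end{lemma}

\begin{proof}
If $r\le2t$, we interpolate the step function exactly, with degree at most $r\le\sqrt{2rt}$.

Suppose that $r>2t$. Let $e=\lceil\sqrt{r/t}\,(2t\log r+3t)\rceil$ and $C(z)=C_e(1+(2t-z)/r)$. By Fact~\ref{fact:cheb}, we have $|C(z)|\le1$ for $z\in[2t,r]$, and $C(z)\ge r^{2t}2^{3t-1}$ for $z\in[0,t]$. Define
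\[
p_j(z)=C(z)\sum_{y=0}^{j}\frac1{C(y)}\prod_{y'\in[0,2t]\setminus\{y\}}\frac{z-y'}{y-y'} .
\]
This equals the step function on $[0,2t]$. For $z\in[2t+1,r]$, each product has absolute value at most $r^{2t}$, so $|p_j(z)|\le(t+1)2^{1-3t}\le2^{-t}$. The degree is at most $2t+e=O(\sqrt{rt}\log r)$. If it exceeds $r$, we replace $p_j$ by its interpolant on $[0,r]$.

In both cases $\deg p_j\le r$ and $|p_j|\le1$ on the integers in $[0,r]$. Write $p_j(z)=\sum_{i\le\deg p_j}c_i\binom zi$. Then $c_i$ is the $i$th finite difference of $p_j$ at $0$, so $|c_i|\le2^i$. The polynomial $\binom zi$ has weight $1$. The weight bound follows.
\end{proof}

We also need an approximation of OR that tolerates small errors in its input.

\begin{lemma}\label{lem:outer}
Let $s\ge1$ and $k=\lceil\sqrt s\log(8/\alpha)\rceil$. There is a polynomial $q$ of degree $k$ and weight at most $10^k$ such that $|q(Y)|\le2k^2Y/s$ for real $0\le Y\le s$, and $|q(Y)-1|\le\alpha/4$ for real $1\le Y\le s$.
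\end{lemma}

\begin{proof}
Let $q(Y)=1-C_k(1+(1-Y)/s)/C_k(1+1/s)$. The denominator is at least $4/\alpha$ by Fact~\ref{fact:cheb}. For $1\le Y\le s$ the numerator has absolute value at most $1$, which proves the second bound. We have $q(0)=0$ and $|1-q(Y)|\le1$ for $0\le Y\le s$, so the first bound follows from Fact~\ref{fact:markov}. By~\eqref{eq:comp}, $\wt(q)\le1+3^k\cdot3^k\le10^k$.
\end{proof}

\subsection{Privacy Preliminaries}

The \emph{$L_1$-sensitivity} of a vector-valued function $f$ is the maximum of $\|f(\D)-f(\D')\|_1$ over neighboring databases. The following facts are standard~\cite{DMNS06,DR14}.

\begin{lemma}[Laplace mechanism]\label{lem:lap}
If $f$ has $L_1$-sensitivity at most $\Delta$, then adding independent Laplace noise of scale $\Delta/\epsilon$ to its entries is $\epsilon$-differentially private. A Laplace variable of scale $b$ exceeds $b\ln(1/\gamma)$ in absolute value with probability $\gamma$.
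\end{lemma}

\begin{lemma}[Composition and group privacy]\label{lem:comp}
Running at most $V$ adaptively chosen $(\epsilon/V)$-differentially private algorithms is $\epsilon$-differentially private. An $(\epsilon/\ell)$-differentially private algorithm satisfies the inequality of $\epsilon$-differential privacy for databases that differ in at most $\ell$ records.
\end{lemma}

\section{Colored Dominance Counting with Pure Differential Privacy}\label{sec:main}

In this section, we prove Theorem~\ref{thm:general}. If $K\ge d$, there are only $(m+1)^d\le2^{K\lambda}$ queries, and we release all their counts by Lemma~\ref{lem:lap}. So assume that $K<d$. Since $ds\ge\kappa+1$, we also have $K\ge\kappa+1$. We set
\[
r=\left\lceil\frac{d(\kappa+1)}K\right\rceil,\quad
k=\left\lceil\sqrt s\log\frac8\alpha\right\rceil,\quad
t=\kappa+\left\lceil\log\frac{8ks}\alpha\right\rceil,\quad
h=\left\lceil\frac{2dt}r\right\rceil .
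\]
Let $g$ and $p_0,\dots,p_\kappa$ be given by Lemma~\ref{lem:inner} for $r$ and $t$. Let $q$ be given by Lemma~\ref{lem:outer}, and put $G=2gk$.

We have $r\le d$, $sr(\kappa+1)\le2K^2$ and $t=O((\kappa+1)\lambda)$. Moreover $g=O(\sqrt{rt}\,\lambda)$ and $k=O(\sqrt s\,\lambda)$. Therefore
\begin{equation}\label{eq:params}
h=O(K\lambda),\qquad G=O(\sqrt{srt}\,\lambda^2)=O(K\lambda^{5/2}).
\end{equation}

\paragraph{Algorithm Overview.}
In Step 1 we grow a decision tree on the query, using noisy scores to choose the branching coordinates. In Step 2 we store a noisy polynomial at each leaf. A query follows the tree to a leaf and evaluates its polynomial. All noise is Laplace noise of one scale, which we fix in Section~\ref{sec:together}. Until then, $\eta$ denotes an upper bound on the absolute values of all noise variables.

\subsection{Step 1: Building the Tree}

Each node has a set $A\subseteq[1,d]$ of \emph{resolved} coordinates and a vector $u\in[0,m]^d$ of upper bounds. A query $\tau$ that reaches the node will satisfy
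\begin{equation}\label{eq:inv}
\tau_i=u_i\ \text{ for } i\in A,\qquad \tau_i\le u_i\ \text{ for } i\notin A.
\end{equation}
At the root, $A=\emptyset$ and $u=(m,\dots,m)$. A coordinate $i$ is \emph{open} if $i\notin A$ and $u_i\ge1$.

For a point $x$, we count its certain and its possible violations:
\[
a(x)=|\{i\in A:x_i<u_i\}|,\qquad b(x)=|\{i\notin A:x_i<u_i\}|.
\]
At this node, $x$ is \emph{dead} if $a(x)>\kappa$. Otherwise it is \emph{light} if $b(x)\le r$, and \emph{heavy} if $b(x)>r$.

A node is a leaf if $|A|=h$ or no coordinate is open. At any other node we compute, for each open coordinate $i$,
\[
\score_i=\sum_{x\text{ heavy},\ x_i<u_i}2^{-a(x)} .
\]
Here and below, sums range over the points of all records, with multiplicity. We add noise to the scores and let the \emph{pivot} $i$ be the coordinate with the largest noisy score. The node gets two children.
\begin{itemize}
\item The \emph{yes-child} adds $i$ to $A$. A query goes there if $\tau_i=u_i$.
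\item The \emph{no-child} decreases $u_i$ by one. A query goes there if $\tau_i<u_i$.
\end{itemize}
Both steps preserve~\eqref{eq:inv}, so every query reaches a unique leaf.

\begin{lemma}\label{lem:size}
For every outcome of the noise, the tree has at most $V=(dm+1)^{h+1}$ nodes.
\end{lemma}

\begin{proof}
Each step decreases $\sum_{i\notin A}u_i$, so the depth is at most $dm$. A node is determined by its depth and by the positions of the at most $h$ yes-steps on its path.
\end{proof}

\begin{lemma}\label{lem:heavy}
At every leaf, the number of heavy points is at most $\alpha n/8+2^\kappa h\eta$.
\end{lemma}

\begin{proof}
If no coordinate is open, then $b(x)=0$ for all $x$, and no point is heavy. Otherwise the path to the leaf has exactly $h$ yes-steps. We follow the potential
\[
\Phi=\sum_{x\text{ heavy}}2^{-a(x)}
\]
along this path. At the root, $\Phi\le sn$. In either kind of step, $a(x)$ does not decrease and $b(x)$ does not increase. So no point becomes heavy, and the contribution of each point to $\Phi$ does not increase.

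At an internal node,
\[
\sum_{i\text{ open}}\score_i=\sum_{x\text{ heavy}}2^{-a(x)}b(x)\ge r\Phi .
\]
Hence the true score of the pivot $i$ is at least $r\Phi/d-2\eta$. In a yes-step, every heavy point with $x_i<u_i$ has $a(x)$ increased by one, and so it loses at least half of its contribution. The new potential is thus at most
\[
\Phi-\tfrac12\score_i\le\left(1-\frac r{2d}\right)\Phi+\eta .
\]
After $h$ yes-steps, $\Phi\le e^{-hr/(2d)}sn+h\eta\le2^{-t}sn+h\eta$. Each heavy point contributes at least $2^{-\kappa}$, and $2^{\kappa-t}s\le\alpha/8$ by the choice of $t$.
\end{proof}

\subsection{Step 2: Polynomials at the Leaves}

We encode a query by the $dm$ Boolean variables $y_{i,c}$, for $i\in[1,d]$ and $c\in[1,m]$, where $y_{i,c}=1$ if and only if $\tau_i=c$. Fix a leaf. For a point $x$, the linear polynomial
\[
z_x=\sum_{i\notin A}\ \sum_{c=x_i+1}^{m}y_{i,c}
\]
counts the unresolved coordinates that $x$ violates. For a record $R$, define
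\[
Y_R=\sum_{x\in R,\ x\text{ light}}p_{\kappa-a(x)}(z_x)^2,\qquad f_R=q(Y_R).
\]
The polynomial $f_R$ depends only on $R$ and on the pair $(A,u)$ of the leaf.

\begin{lemma}\label{lem:record}
The polynomial $f_R$ has degree at most $G$ and weight at most $W=(40s)^k(2dm)^G$. Let $\tau$ reach the leaf, and let $I_R$ be $1$ if some light point of $R$ matches $\tau$, and $0$ otherwise. Then $|f_R(\tau)-I_R|\le\alpha/4$.
\end{lemma}

\begin{proof}
We have $\wt(z_x)\le dm$. By~\eqref{eq:comp}, each $p_j(z_x)$ has weight at most $2(2dm)^g$. So $Y_R$ has degree at most $2g$ and weight at most $4s(2dm)^{2g}$. Applying~\eqref{eq:comp} to $q$ gives the first claim.

Let $x$ be light. By~\eqref{eq:inv}, it violates exactly $a(x)+z_x(\tau)$ coordinates, and $z_x(\tau)\le b(x)\le r$. By Lemma~\ref{lem:inner}, its term in $Y_R(\tau)$ equals $1$ if $x$ matches $\tau$. Otherwise the term lies between $0$ and $4^{-t}$.

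If $I_R=1$, then $1\le Y_R(\tau)\le s$, and Lemma~\ref{lem:outer} gives the claim. If $I_R=0$, then $0\le Y_R(\tau)\le s4^{-t}$. Lemma~\ref{lem:outer} and $2^{-t}\le\alpha/(8k)$ then give $|f_R(\tau)|\le2k^24^{-t}\le\alpha/4$.
\end{proof}

There are at most $M=(dm+1)^G$ monomials of degree at most $G$. At each leaf we compute $F=\sum_{R\in\D}f_R$ and add noise to the coefficient of every such monomial, including the coefficients that are zero. We store the resulting polynomial $F^*$. The answer to a query $\tau$ is $F^*(\tau)$, taken at the leaf that $\tau$ reaches.

\subsection{Putting It Together}\label{sec:together}

Let $\Delta=\max\{ds,2W\}$. All noise variables have scale $\Delta V/\epsilon$.

{\bf Privacy.}
The pair $(A,u)$ of a node is determined by values released earlier. Given this pair, a record contributes a number between $0$ and $s$ to each score. So the score vector has $L_1$-sensitivity at most $ds$. By Lemma~\ref{lem:record}, the coefficient vector of $F$ has $L_1$-sensitivity at most $2W$. Thus the release at each node is $(\epsilon/V)$-differentially private. By Lemmas~\ref{lem:size} and~\ref{lem:comp}, the construction is $\epsilon$-differentially private.

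{\bf Accuracy.}
Since $M\ge d$, we draw at most $VM$ noise variables. With probability at least $1-\beta$, all of them are bounded by
\[
\eta=\epsilon^{-1}\Delta V\ln(VM/\beta).
\]
Assume this, and consider any query $\tau$ and its leaf. Dead points do not match $\tau$. So $\sum_RI_R$ differs from $\cnt_\kappa(\tau,\D)$ by at most the number of heavy points. Lemma~\ref{lem:record} gives $|F(\tau)-\sum_RI_R|\le\alpha n/4$. Every monomial evaluates to $0$ or $1$, so $|F^*(\tau)-F(\tau)|\le M\eta$. With Lemma~\ref{lem:heavy}, we get
\[
|F^*(\tau)-\cnt_\kappa(\tau,\D)|\le\frac{3\alpha n}8+(2^\kappa h+M)\eta .
\]
By~\eqref{eq:params} and $\kappa\le K$, each of $V$, $M$, $\Delta$ and $2^\kappa h$ is at most $2^{O(K\lambda^4)}$. This is the claimed error.

{\bf Time and space analysis.}
The scores at a node take $O(nsd)$ time. At a leaf, each $f_R$ can be expanded with $\mathrm{poly}(M,s)$ operations. The structure holds $O(VM)$ numbers. A query follows at most $dm$ edges and evaluates at most $M$ monomials. All these bounds are as claimed for a suitable $N=2^{O(K\lambda^4)}$, which proves Theorem~\ref{thm:general}.

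\section{Counting Marginals and Patterns}\label{sec:apps}

\subsection{Marginals}

\begin{proof}[Proof of Theorem~\ref{thm:marg}]
Map a record $x$ to the single point $(x_1,\dots,x_d,1-x_1,\dots,1-x_d)$. A marginal sets $\tau_i=1$ if it requires $x_i=1$, and $\tau_{d+i}=1$ if it requires $x_i=0$. All other entries of $\tau$ are $0$. Apply Theorem~\ref{thm:general} in dimension $2d$ with $m=s=1$ and $\kappa=0$.
\end{proof}

\subsection{Wildcards and Mismatches}

\begin{proof}[Proof of Theorem~\ref{thm:wild}]
Identify $\Sigma$ with $[1,\sigma]$, and let $d=2\ell+\kappa+1$ and $m=\max\{\sigma,\ell\}$. We map each nonempty suffix of a document to a point of $[0,m]^d$. For each of the $\ell$ offsets, the point has two coordinates. They are $(c,\sigma+1-c)$ if the suffix has the letter $c$ at that offset, and $(0,0)$ if the suffix is too short. The last $\kappa+1$ coordinates all equal the length of the suffix.

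We map a pattern $P$ to a query in the same way. A letter $c$ gives $(c,\sigma+1-c)$. A wildcard, or an offset beyond the end of $P$, gives $(0,0)$. The last $\kappa+1$ coordinates equal $|P|$.

A suffix shorter than $P$ violates the last $\kappa+1$ coordinates, so it does not match. Any other suffix violates exactly one coordinate for each mismatch, and no others. Hence the matching points are exactly the $\kappa$-occurrences of $P$.

For \doc, the points of a document form one record, and we apply Theorem~\ref{thm:general} with $s=\ell$.

For \sub, we pad each document to exactly $\ell$ points with copies of the zero vector, which matches no pattern. We treat the $n\ell$ points as separate records. We apply Theorem~\ref{thm:general} with $s=1$, accuracy parameter $\alpha/\ell$ and privacy parameter $\epsilon/\ell$. Replacing a document changes at most $\ell$ records, so Lemma~\ref{lem:comp} gives $\epsilon$-differential privacy. The extra factors of $\ell$ are absorbed in $N$.
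\end{proof}

\subsection{Sets of Patterns}

We first restrict attention to frequent substrings, using the following result.

\begin{lemma}[{\cite[Theorem 1]{BBGS24}}]\label{lem:bbgs}
There is an $\epsilon$-differentially private algorithm, running in time $\mathrm{poly}(n,\ell,|\Sigma|)$, that outputs a trie with an estimate at each node. Strings outside the trie have estimate $0$. With probability at least $1-\beta$, the estimate of every $P\in\Sigma^{[1,\ell]}$ is within
\[
E_0=O\left(\epsilon^{-1}\ell\log\ell\,(\log^2(n\ell/\beta)+\log|\Sigma|)\right)
\]
of the number of documents that contain $P$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Run Lemma~\ref{lem:bbgs} with parameters $\epsilon/2$ and $\beta/2$. Let $\mathcal F$ be the set of nonempty strings all of whose nonempty prefixes have estimate greater than $\alpha n/2+E_0$. Let $P_1,\dots,P_{d'}$ be the strings of $\mathcal F$ that are not proper prefixes of other strings of $\mathcal F$. Put $d=\lfloor2\ell/\alpha\rfloor$. If $d'>d$, we stop and report failure.

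Suppose that the estimates are accurate. Then each $P_i$ occurs in more than $\alpha n/2$ documents. At most one $P_i$ starts at any given position of a document, so a document contains at most $\ell$ of them. Thus $d'\le d$, and we do not stop. Moreover, a string outside $\mathcal F$ has a prefix that occurs in at most $\alpha n/2+2E_0$ documents, and the same bound then holds for the string itself.

Map each document to the point $x\in[0,\ell]^d$ in which $x_i$ is the length of the longest prefix of $P_i$ that occurs in the document. For $i>d'$ we set $x_i=0$. Apply Theorem~\ref{thm:general} to these points with $m=\ell$, $s=1$, $\kappa=0$ and parameters $\epsilon/2$ and $\beta/2$. We store the result and the trie of $\mathcal F$, which has at most $d\ell+1$ nodes. The two stages together are $\epsilon$-differentially private.

Now let $\mathcal Q$ be a query. If $\mathcal Q\not\subseteq\mathcal F$, we answer $0$, with error at most $\alpha n/2+2E_0$. Otherwise, we assign each $P\in\mathcal Q$ to an index $i$ such that $P$ is a prefix of $P_i$. Let $\tau_i$ be the largest length of a string assigned to $i$, or $0$ if there is none. A document contains all strings of $\mathcal Q$ exactly when its point matches $\tau$. We return the estimate for $\tau$. In both cases the error is as claimed, after absorbing factors polynomial in $\ell$ into $N$.
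\end{proof}

\section{Lower Bounds}\label{sec:lower}

We use two known results.

\begin{lemma}[\cite{Raz03,She11}]\label{lem:rank}
Let $B$ be the matrix indexed by pairs of subsets of $[1,d]$, with $B_{Z,T}=1$ if $Z\cap T=\emptyset$ and $B_{Z,T}=0$ otherwise. Every real matrix that is entrywise within $1/3$ of $B$ has rank $2^{\Omega(\sqrt d)}$.
\end{lemma}

\begin{lemma}[\cite{RS10}]\label{lem:sign}
Index rows and columns by subsets $Z,T$ of $[1,\mu]\times[1,\mu^2]$. Suppose that the entry $(Z,T)$ of a real matrix is negative if $Z\cap T$ meets every block $\{i\}\times[1,\mu^2]$, and positive otherwise. Then the matrix has rank $2^{\Omega(\mu)}$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We write $T$ for the marginal that requires all attributes in $T$ to be $1$.

{\bf Linear decoders.}
For $Z\subseteq[1,d]$, take $n$ copies of the record whose zeros are exactly $Z$. The count of $T$ is $nB_{Z,T}$. Dividing the answers by $n$ gives a matrix within $1/3$ of $B$. Its rank is at most the dimension of the decoder, so Lemma~\ref{lem:rank} applies.

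{\bf Threshold decoders.}
Let $\mu=\lfloor d^{1/3}\rfloor$, and identify $\mu^3$ of the attributes with $[1,\mu]\times[1,\mu^2]$. For a set $Z$ and $i\in[1,\mu]$, let $R_i$ be the record whose zeros are the elements of $Z$ in block $i$. Form a database from $R_1,\dots,R_\mu$ in which each appears at least $\lfloor n/\mu\rfloor\ge n/(2d^{1/3})$ times.

The count of $T$ is zero if $Z\cap T$ meets every block, and at least $n/(2d^{1/3})$ otherwise. So the answer exceeds $\theta=n/(4d^{1/3})$ exactly in the second case. Let $w_Z$ be the decoder's vector for this database and threshold. For small $\gamma>0$, the matrix with entries $\langle w_Z,\varphi(T)\rangle-\gamma$ has the signs required by Lemma~\ref{lem:sign}. Its rank exceeds the dimension of the decoder by at most one.

{\bf Our decoder.}
Consider the tree built for Theorem~\ref{thm:marg}. Number its leaves $1,2,\dots$ in depth-first order, visiting yes-children first. For leaf $v$ with pair $(A,u)$, let $\pi_v=\prod_{i\in A}y_{i,u_i}$, and let $F_v^*$ be its stored polynomial.

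If $\tau$ reaches leaf $v$, then $\pi_v(\tau)=1$. For $v'<v$, the paths to $v'$ and $v$ separate at a node where $v'$ takes the yes-child and $\tau$ takes the no-child. Hence $\pi_{v'}(\tau)=0$.

There are finitely many queries. So we can increase $\theta$ slightly, without changing which answers exceed it, until no answer equals $\theta$. Then, for all sufficiently large $\Lambda$, the polynomial
\[
\sum_v\Lambda^{-v}\,\pi_v\cdot(F^*_v-\theta)
\]
is positive exactly at the queries whose answer exceeds $\theta$. Its degree is at most $h+G$. We let $\varphi$ list all monomials of at most this degree in the $2d$ query variables. By~\eqref{eq:params}, there are $2^{O(d^{1/3}\log^4(d/\alpha))}$ of them.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BFS86} L.~Babai, P.~Frankl, and J.~Simon. Complexity classes in communication complexity theory. In \emph{FOCS}, 1986.

\bibitem{BCD07} B.~Barak, K.~Chaudhuri, C.~Dwork, S.~Kale, F.~McSherry, and K.~Talwar. Privacy, accuracy, and consistency too: a holistic solution to contingency table release. In \emph{PODS}, 2007.

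\bibitem{BBGS24} G.~Bernardini, P.~Bille, I.~L. G{\o}rtz, and T.~A. Steiner. Differentially private substring and document counting with near-optimal error. arXiv:2412.13813, 2024.

\bibitem{BLR08} A.~Blum, K.~Ligett, and A.~Roth. A learning theory approach to non-interactive database privacy. In \emph{STOC}, 2008.

\bibitem{BGK15} R.~Bottesch, D.~Gavinsky, and H.~Klauck. Correlation in hard distributions in communication complexity. In \emph{APPROX/RANDOM}, 2015.

\bibitem{BKT19} M.~Bun, R.~Kothari, and J.~Thaler. Quantum algorithms and approximating polynomials for composed functions with shared inputs. In \emph{SODA}, 2019.

\bibitem{CTUW14} K.~Chandrasekaran, J.~Thaler, J.~Ullman, and A.~Wan. Faster private release of marginals on small databases. In \emph{ITCS}, 2014.

\bibitem{CKKL12} M.~Cheraghchi, A.~Klivans, P.~Kothari, and H.~K. Lee. Submodular functions are noise stable. In \emph{SODA}, 2012.

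\bibitem{DKR25} I.~Diakonikolas, D.~M. Kane, and L.~Ren. Faster algorithms for agnostically learning disjunctions and their implications. In \emph{COLT}, 2025.

\bibitem{DMNS06} C.~Dwork, F.~McSherry, K.~Nissim, and A.~Smith. Calibrating noise to sensitivity in private data analysis. In \emph{TCC}, 2006.

\bibitem{DR14} C.~Dwork and A.~Roth. The algorithmic foundations of differential privacy. \emph{Found. Trends Theor. Comput. Sci.}, 9(3--4), 2014.

\bibitem{GHW26} P.~Guo, R.~Holland, and H.~Wu. Fast and optimal differentially private frequent-substring mining. arXiv:2603.09166, 2026.

\bibitem{GHRU11} A.~Gupta, M.~Hardt, A.~Roth, and J.~Ullman. Privately releasing conjunctions and the statistical query barrier. In \emph{STOC}, 2011.

\bibitem{HR10} M.~Hardt and G.~N. Rothblum. A multiplicative weights mechanism for privacy-preserving data analysis. In \emph{FOCS}, 2010.

\bibitem{HRS12} M.~Hardt, G.~N. Rothblum, and R.~A. Servedio. Private data release via learning thresholds. In \emph{SODA}, 2012.

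\bibitem{KLS96} J.~Kahn, N.~Linial, and A.~Samorodnitsky. Inclusion-exclusion: exact and approximate. \emph{Combinatorica}, 16(4), 1996.

\bibitem{KW82} D.~J. Kleitman and K.~J. Winston. On the number of graphs without 4-cycles. \emph{Discrete Math.}, 41(2), 1982.

\bibitem{KS04} A.~R. Klivans and R.~A. Servedio. Learning DNF in time $2^{\tilde O(n^{1/3})}$. \emph{J. Comput. Syst. Sci.}, 68(2), 2004.

\bibitem{Raz03} A.~A. Razborov. Quantum communication complexity of symmetric predicates. \emph{Izvestiya: Mathematics}, 67(1), 2003.

\bibitem{RS10} A.~A. Razborov and A.~A. Sherstov. The sign-rank of $\mathrm{AC}^0$. \emph{SIAM J. Comput.}, 39(5), 2010.

\bibitem{She11} A.~A. Sherstov. The pattern matrix method. \emph{SIAM J. Comput.}, 40(6), 2011.

\bibitem{Ste24} T.~A. Steiner. Differentially private approximate pattern matching. In \emph{ITCS}, 2024.

\bibitem{TUV12} J.~Thaler, J.~Ullman, and S.~Vadhan. Faster algorithms for privately releasing marginals. In \emph{ICALP}, 2012.

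\bibitem{UV11} J.~Ullman and S.~Vadhan. PCPs and the hardness of generating private synthetic data. In \emph{TCC}, 2011.

\end{thebibliography}
\end{document}
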